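\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\rr{\mathbb R}
\def\E{\mathbb E}
\def\d{{\rm d}}
\def\e{{\rm e}}
\def\cW{{\cal W}}
\def\cK{{\cal K}}
\def\cM{{\cal M}}
\def\cE{{\cal E}}
\def\cN{{\cal N}}
\def\ch{{\sf c}}
\def\sh{{\sf s}}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\def\proof{\noindent{\bf Proof. }}
\def\qed{\hfill$\Box$\medskip}

\begin{document}
\title{On the damping of thermal excitations\\ in the $P(\phi)_2$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Excitations of an interacting quantum field in a heat bath are expected to have a finite lifetime. We prove exponential damping for the $\lambda\phi^4_2$ model in the limit of high temperature followed by weak effective coupling $g=\lambda/\beta$. The two point function at momentum $p$ oscillates with the thermal mass and decays at the rate $g^2\log(1/g)/\bigl(32\pi(1+p^2)^{3/2}\bigr)$.
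\end{abstract}

\section{Introduction}

A particle can travel through the vacuum forever, but it should not do so through a heat bath. Narnhofer, Requardt and Thirring \cite{NRT} gave a first precise version of this expectation: thermal quasi-particles with a sharp dispersion law do not scatter. Bros and Buchholz \cite{BB1} then wrote the thermal two point function as a superposition of free ones multiplied by {\em damping factors}. These factors are analytic if the relativistic KMS condition \cite{BB2} holds. For the $P(\phi)_2$ model that condition was verified by G\'erard and J\"akel \cite{GeJ2}, and for $n$-point functions by J\"akel and Robl \cite{JR}.

These results hold equally for the free field, so they cannot decide how an interaction damps an excitation. To our knowledge, no damping rate has been rigorously computed in an interacting relativistic model. The closest result is due to Lukkarinen and Spohn \cite{LS}. They obtained exponential decay of equilibrium time correlations for the weakly nonlinear lattice Schr\"odinger equation, in dimension at least four and for short kinetic times. The derivation of the wave kinetic equation by Deng and Hani \cite{DH} requires dimension at least three. In one dimension the golden rule rate itself diverges, because waves with almost equal velocities interact for a long time. For lattice fermions, Young, Lloyd and von Keyserlingk \cite{YLK} have predicted that this enhances the decay rate by a logarithm.

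We determine the damping for the $\lambda\phi^4_2$ model of mass one. Let $\lambda=g\beta$. We take the infinite volume limit, then $\beta\to0$, then $g\to0$, and prove
\[
\beta\,\widehat{\cW}_\beta(t,p)\ \sim\ \frac{\cos\bigl(t\sqrt{p^2+1+g/4}\bigr)}{1+p^2}\,
\exp\Bigl(-\frac{g^2\log(1/g)}{32\pi(1+p^2)^{3/2}}\;t\Bigr)
\]
for times $t$ equal to any fixed multiple of the lifetime. The precise statements are Theorems \ref{classical} and \ref{main}. The order of the limits is essential to the proof; weak coupling at fixed temperature is not covered.

The first step is a real time classical limit, valid for every $g>0$. Such a limit is widely used in physics \cite{GR,AS}, and was proved for a one-dimensional Bose gas in \cite{FKSS}. In the second step we avoid diagrammatic expansions. The classical equation differs from the sinh-Gordon equation by a term of order $g^2$, and the logarithm makes the lifetime shorter than $g^{-2}$. We can therefore use the sinh-Gordon Lax pair \cite{AKNS} to show that a wave packet only picks up a random phase, and to find the law of this phase. The use of Weyl functions and their conservation laws for white noise data follows Killip, Murphy and Visan \cite{KMV}.

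\subsection{Content of the Paper}

Section \ref{s2} describes the quantum model and its classical counterpart. In Section \ref{s3} the Euclidean approach is used to prove the high temperature limit. Section \ref{s4} introduces the Riccati variable and its approximate conservation laws. The damping theorem is stated and proved in Section \ref{s5}, and Section \ref{s6} relates it to the damping factors of Bros and Buchholz.

\section{The $\lambda\phi^4_2$ model at positive temperature}\label{s2}

\subsection{Preliminary Material}

\paragraph{The quantum model}
The interaction is $\frac{\lambda}{4!}:\!\varphi^4\!:$, Wick ordered with respect to the vacuum covariance of mass one. With the thermal ordering of \cite{GeJ2}, this corresponds up to a constant to
\[
P(\varphi)=\frac\lambda{4!}(\varphi^4+6c_\beta\varphi^2),\qquad
c_\beta=\int\frac{\d p}{2\pi\nu(p)}\,\frac1{\e^{\beta\nu(p)}-1},\qquad \nu(p)=\sqrt{1+p^2}.
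\]
Note that $\beta c_\beta\to\frac12$ as $\beta\to0$. Let $\Omega_\beta$, $L_\beta$ and $\varphi_\beta$ be the KMS vector, the Liouvillean and the time-zero field. The two point function is defined by
\[
\bigl(\varphi_\beta(h_1)\Omega_\beta,\e^{itL_\beta}\varphi_\beta(h_2)\Omega_\beta\bigr)=\int h_1(y)h_2(x)\,\cW_\beta(t,x-y)\,\d x\,\d y
\]
for real $h_1,h_2\in C_0^\infty(\rr)$.

We use two facts from \cite{HK,GeJ1}. First, the Euclidean measure $\mu_\infty$ on $S_\beta\times\rr$ is the ground state path measure of the $P(\phi)_2$ Hamiltonian $H_C$ on the circle $S_\beta$, with $x$ as imaginary time. Second, the Schwinger functions of $\mu_\infty$ are the limits of those of the Gibbs states in periodic boxes. Euclidean two point functions are Laplace transforms of spectral measures, so $\cW_\beta$ is the limit of the box two point functions too.

\paragraph{The classical model}
For $g>0$ consider
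\begin{equation}\label{nlw}
u_{tt}-u_{xx}+U'(u)=0,\qquad U(u)=\tfrac12u^2+\tfrac g{24}u^4 .
\end{equation}
Let $\psi>0$ be the ground state of $-\frac12\partial_u^2+U$, and set $D=\psi'/\psi$. Under the Gibbs measure at unit temperature, the Cauchy data are the stationary solution of
\begin{equation}\label{gibbs}
\d u=D(u)\,\d x+\d B,\qquad u_t\,\d x=\d W,
\end{equation}
where $B,W$ are independent Brownian motions in $x$. McKean and Vaninsky \cite{MV} proved that these data almost surely give a unique global continuous solution of (\ref{nlw}), and that the flow preserves the Gibbs measure. Put
\[
\cW_g(t,x)=\E[u(t,x)u(0,0)],\qquad \widehat\cW_g(t,p)=\int\e^{-ipx}\cW_g(t,x)\,\d x .
\]
By reflection symmetry $\widehat\cW_g$ is real. Since $U-\frac12u^2$ is convex, the theorems of Brascamp and Lieb \cite{BL} and the Cauchy--Schwarz inequality give
\begin{equation}\label{bl}
D'\le-1,\qquad |\widehat\cW_g(t,p)|\le\widehat\cW_g(0,p)\le(1+p^2)^{-1}.
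\end{equation}
In particular $u(t,x)$ has Gaussian tails, uniformly in $g$.

\section{Euclidean approach and high temperature limit}\label{s3}

In this section $g>0$ is fixed and $\lambda=g\beta$.

\begin{lemma}\label{static}
As $\beta\to0$, the joint laws and all moments of the time-zero Wick powers $\beta^{j/2}\!:\!\varphi^j\!:\!(h)$, $j\le3$, $h\in C_0^\infty(\rr)$, converge to those of $\int hu^j\,\d x$ under {\rm(\ref{gibbs})}.
\end{lemma}

\proof Write the Euclidean field as $\beta^{1/2}\phi=q(x)+q_\perp(\tau,x)$, where $q$ is the average over $S_\beta$. Under the free measure, $q$ has covariance $\frac12\e^{-|x|}$. The field $q_\perp$ is independent of $q$ and has covariance
\[
\sum_{n\ne0}(2\nu_n)^{-1}\e^{-\nu_n|x|}\e^{2\pi in\tau/\beta},\qquad \nu_n=\nu(2\pi n/\beta).
\]
This is $\beta$ times a kernel with a logarithmic singularity and range $\beta$. Hence the Wick powers of $q_\perp$, averaged over $S_\beta$ or tested against $h(x)$, tend to zero in every $L^r$, $r<\infty$.

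As $\beta c_\beta\to\frac12$, the interaction $V_\beta$ of $H_C$ thus differs from $gq^4/24$ by a term tending to zero in every $L^r$. Nelson's estimate \cite{Si} bounds $\e^{-V_\beta}$ in every $L^r$, uniformly for small $\beta$. The free part of $H_C$ has gap one, so its semigroup is uniformly hypercontractive. The Feynman--Kac--Nelson formula and H\"older's inequality now give $\|\e^{-H_C}-\e^{-H_C^\circ}\|\to0$, where $H_C^\circ$ has the interaction $gq^4/24$.

The operator $H_C^\circ$ has gap at least one, and its ground state is $\psi$ tensored with the vacuum of $q_\perp$. So the two ground states approach each other in $L^2$, and by hypercontractivity in every $L^r$. The same then holds for the densities of the two path measures with respect to the free measure on any bounded strip. This proves the lemma. \qed

\begin{theorem}\label{classical}
For every $g>0$ and $t\in\rr$, $\ \lim_{\beta\to0}\beta\,\cW_\beta(t,\cdot)=\cW_g(t,\cdot)$ in ${\cal D}'(\rr)$.
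\end{theorem}

\proof We work in a periodic box, whose length tends to infinity before any other limit is taken. Let $H$ be the Hamiltonian and $\varrho$ the Gibbs density matrix. Set $\langle A\rangle={\rm Tr}\,\varrho A$ and $\|A\|_\beta=\|A\varrho^{1/2}\|_{\rm HS}$. For the moment, $u=\beta^{1/2}\varphi$ and $\dot u=\beta^{1/2}\pi$ denote the quantum fields. They satisfy $[u(h),\dot u(h')]=i\beta(h,h')$ and, between eigenvectors of $H$, the field equations
\[
i[H,u(h)]=\dot u(h),\qquad \ddot u(h):=i[H,\dot u(h)]=u(h'')\,-:\!U'(u)\!:\!(h).
\]
By Lemma \ref{static}, $\|u(h)\|_\beta$ and $\|\ddot u(h)\|_\beta$ remain bounded. By the spectral theorem so does $\|\dot u(h)\|_\beta$, and
\begin{equation}\label{comm}
\|[u(h),\varrho^{1/2}]\|_{\rm HS}\le C\beta\|\dot u(h)\|_\beta\to0 .
\end{equation}

{\em The momenta.} Let $w=\e^{iu(h_1)}\e^{is\dot u(h)}$. In an eigenbasis of $H$ one has $\varrho_i-\varrho_j=(\varrho_i+\varrho_j)\tanh\frac\beta2(E_j-E_i)$. As $|\tanh y-y|\le y^2$,
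\[
\Bigl|\langle[w,u(h)]\rangle+\tfrac{i\beta}2\langle w\dot u(h)+\dot u(h)w\rangle\Bigr|\le C\beta^2\|\ddot u(h)\|_\beta .
\]
The commutation relations turn this into $\partial_s\langle w\rangle=-s\|h\|_2^2\langle w\rangle+O(\beta)$. Together with Lemma \ref{static} and the Weyl relations, it follows that the expectation of any product of Weyl operators converges to its value under (\ref{gibbs}).

{\em Picard iteration.} Let a star denote convolution in $x$ with a mollifier. Choose a real $\cN\in C_0^\infty(\rr)$ equal to $U'$ on $[-K,K]$, with $|\cN|\le|U'|$ and $|\cN'|\le CK^2$. Let $v_0$ be the solution of the free wave equation with the Cauchy data of $u_*$. With $(Gf)(t,x)=\frac12\int_0^t\int_{|y-x|<t-s}f(s,y)\,\d y\,\d s$ we have
\[
u_*=v_0-G\,(:\!U'(u)\!:)_*,\qquad\hbox{and we define}\qquad v_{n+1}=v_0-G\,\cN(v_n).
\]
Left and right multiplications commute on Hilbert--Schmidt operators. As in \cite{Co}, the joint spectral theorem therefore gives, for selfadjoint $A,A'$,
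\[
\|\cN(A)-\cN(A')\|_\beta\le\|\cN'\|_\infty\bigl(\|A-A'\|_\beta+2\|[A,\varrho^{1/2}]\|_{\rm HS}\bigr).
\]
By invariance of the state, $\Delta_n(t)=\|u_*(t,x)-v_n(t,x)\|_\beta$ satisfies, for $t\ge0$,
\[
\Delta_{n+1}(t)\le\varepsilon t^2+CK^2\int_0^t(t-s)\Delta_n(s)\,\d s,
\]
where $\varepsilon=\|(:\!U'(u)\!:)_*-\cN(u_*)\|_\beta+CK^2\|[u_*,\varrho^{1/2}]\|_{\rm HS}$ is evaluated at one point. On a bounded time interval this yields
\[
\Delta_n(t)\le C\varepsilon\,\e^{CKt}+C(CKt)^{2n}/(2n)!\,.
\]
Let $\beta\to0$ and then remove the mollifier. By Lemma \ref{static} and (\ref{comm}), $\varepsilon$ becomes $\|U'(u)-\cN(u)\|_{L^2}\le C\e^{-K^2/C}$. Letting $n\to\infty$ and then $K\to\infty$ makes $\Delta_n$ vanish. The same estimate holds for the classical solution and the classical iterates.

It remains to pass to the limit $\beta\to0$ in $\langle u(h_1)v_n(t,x)\rangle$, with $n$, $K$ and the mollifier fixed. The term $\langle u(h_1)v_0\rangle$ converges by Lemma \ref{static}, since time reversal gives $\langle u(h_1)\dot u(h)\rangle=\frac{i\beta}2(h_1,h)$. To treat $v_n-v_0$, use Fourier inversion for $\cN$ and the Dyson series for a bounded perturbation of $v_0$. By induction, $v_n-v_0$ is approximated in norm, uniformly in $\beta$, by integrals of products of Weyl operators against fixed finite measures. Likewise $u(h_1)$ is approximated in $\|\cdot\|_\beta$ by integrals of Weyl operators. The same expansions hold classically, so dominated convergence concludes the proof. Negative times follow by time reversal. \qed

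\section{The Riccati variable}\label{s4}

From now on $u$ is the classical field and $g$ is small. We set
\[
b=\sqrt g,\qquad \Lambda=\log(1/g),\qquad \ch=\cosh(bu/2),\qquad \sh=\sinh(bu/2).
\]
The spectral parameter $\theta=\xi+i\eta$ has $\xi$ bounded and $g\le\eta\le2$. We write
\[
k=\sinh\theta,\qquad\omega=\cosh\theta,\qquad\delta=\sqrt{g/\eta}\,.
\]
For a random variable, $G=O(a)$ means $\|G\|_{L^q}\le C_qa$ for all $q<\infty$, uniformly in $g$ and $\theta$. We write $\widetilde G=G-\E G$. Thus $\ch=1+O(g)$ and $\sh=bu/2+O(b^3)$.

\subsection{Stochastic estimates at fixed time}

Let ${\cal F}_x$ be the filtration of the increments of $(B,W)$, and let ${\cal A}=\frac12\partial_u^2+D\partial_u$. The ground state energy belonging to $\psi$ is $E_0=\frac12+O(g)$. Integrating the Wronskian of $\psi$ and $\e^{-u^2/2}$ gives
\[
D(u)+u=-\frac{2\e^{u^2/2}}{\psi(u)}\int_u^\infty\Bigl(\frac g{24}y^4-E_0+\frac12\Bigr)\psi(y)\e^{-y^2/2}\,\d y .
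\]
Since $\psi$ is even and decreasing on $\rr^+$, we get $|D(u)+u|\le Cg(1+|u|^3)$. Hence $u=u_0+O(g)$, where $u_0(x)=\int_{-\infty}^x\e^{y-x}\d B(y)$.

Call an adapted process $M$ {\em slow of size $a$} if, for some constant $\varpi\in\rr$,
\[
\d M=(i\varpi M+\alpha_0)\,\d x+\alpha_1\,\d W,\qquad M=O(a),\qquad\alpha_0,\alpha_1=O(a\sqrt\eta).
\]
By It\^o's formula, products of slow processes are slow, and their sizes multiply.

\begin{lemma}\label{parts}
Let $M$ be slow of size $a$, and let $\phi$ be odd with $\phi'(u)=O(1)$. There is a function $\chi$ with $\chi(u),\chi'(u)=O(1)$ such that
\begin{equation}\label{ibp}
\phi(u)M\,\d x=\d(\chi M)-\chi\alpha_0\,\d x-\chi'M\,\d B-\chi\alpha_1\,\d W .
\end{equation}
If $I$ is an interval of length $\ell\le1/\eta$ and $|h|+\ell|h'|\le C$, then
\[
\int_Ih\,\phi(u)M\,\d x=O(a\sqrt\ell),\qquad\int_Ih\,M\circ\d W=O(a\sqrt\ell).
\]
\end{lemma}

\proof Take $\chi=-\int_0^\infty\e^{i\varpi x}\e^{x{\cal A}}\phi\,\d x$, so that $({\cal A}+i\varpi)\chi=\phi$. From $D'\le-1$ we get $|(\e^{x{\cal A}}\phi)'|\le\e^{-x}\e^{x{\cal A}}|\phi'|$. This bounds $\chi'$, and the Poincar\'e inequality in $L^q$ bounds $\chi$. Equation (\ref{ibp}) is It\^o's formula. The two estimates follow from the Burkholder inequality and $\ell\sqrt\eta\le\sqrt\ell$. For $\ell\le1$ the first of them is trivial. \qed

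We say that a stationary adapted process $G$ belongs to $\cK(a,l)$ if
\[
\bigl\|\E[\widetilde G(x)\,|\,{\cal F}_{x-d}]\bigr\|_2\le Ca\,\e^{-d/Cl}\qquad\hbox{for all }d\ge0 .
\]
The operator ${\cal A}$ has gap at least one. So for $l\ge\frac12$ it suffices that $G=O(a)$ and that $G(x)$ lies within $Ca\e^{-d/Cl}$, in $L^2$, of a function of the Cauchy data on $[x-d,x]$.

\begin{lemma}\label{sum}
If $G\in\cK(a,l)$, then $\|\int h\widetilde G\,\d x\|_2\le Ca\sqrt l\,\|h\|_2$. For a family $G_\rho\in\cK(a_\rho,l_\rho)$,
\[
\Bigl\|\int\!\d\rho\!\int\! h_\rho\widetilde G_\rho\,\d x\Bigr\|_2\le C\,\Bigl\|\int\!\d\rho\;a_\rho\sqrt{l_\rho}\,\|h_\rho\|_\infty\,\e^{-{\rm dist}(\cdot,\,{\rm supp}\,h_\rho)/Cl_\rho}\Bigr\|_{L^2(\rr)} .
\]
\end{lemma}

\proof Represent $\widetilde G(x)$ as an It\^o integral over $y<x$. The integrand has $L^2$ norm $K(x-y)$, with $\int_d^\infty K^2\le Ca^2\e^{-2d/Cl}$. Hence $\int_d^\infty K\le Ca\sqrt l\,\e^{-d/Cl}$. Now apply the It\^o isometry and Minkowski's inequality. \qed

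\subsection{Construction of the Riccati variable}

The Lax pair of the sinh-Gordon equation, in projective form, consists of
\begin{align*}
X(r)&=\tfrac b4(1-r^2)u_t+ik\ch\,r+\tfrac{i\omega}2\sh\,(1+r^2),\\
T(r)&=\tfrac b4(1-r^2)u_x+i\omega\ch\,r+\tfrac{ik}2\sh\,(1+r^2).
\end{align*}
Primes on $X,T$ denote derivatives in $r$. Products with $u_t$ and $u_x$ are Stratonovich integrals in $x$. For a solution of (\ref{nlw}), comparison of the coefficients of $1,r,r^2$ gives, at fixed $r$,
\begin{equation}\label{curv}
\partial_tX-\partial_xT+X'T-T'X=\tfrac b4R(u)(1-r^2),
\end{equation}
where $R(u)=b^{-1}\sinh bu-u-\frac g6u^3$. The function $R$ is odd and $R'(u)=O(g^2)$.

For $|r|<1$ let $\Gamma=(1-|r|^2)^{-1}$, and put
\[
n=-\Re X'-2\Gamma\,\Re(\bar rX),\qquad j=-\Re T'-2\Gamma\,\Re(\bar rT).
\]
Then $-2n$ and $-2j$ are the divergences of $X$ and $T$ with respect to the hyperbolic area $\Gamma^2\d^2r$. The white noises drop out:
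\begin{equation}\label{nj}
\begin{gathered}
n=\Gamma\sin\eta\,\bigl(\cosh\xi\;\ch\,(1+|r|^2)+2\sinh\xi\;\sh\,\Re r\bigr)\ \ge\ \sin\eta,\\
j=n\tanh\xi+m,\qquad m=\frac{2\sin\eta}{\cosh\xi}\,\sh\,\Gamma\,\Re r .
\end{gathered}
\end{equation}

\begin{proposition}\label{ric}
The equation $r_x=X(r)$ has a unique stationary solution with $|r|<1$. It is adapted, holomorphic in $\theta$, and real for $\eta=\pi/2$. Moreover:

{\it i)} $r$ is slow of size $\delta$, and $\Gamma$ is slow of size $1$;

{\it ii)} $r(x)=\frac b4\int_{-\infty}^x\e^{ik(x-y)}(u_t+i\omega u)\,\d y+O(\delta^3)$;

{\it iii)} if $\phi(u)=O(1)$, then $\phi(u)\,r^{l_1}\bar r^{\,l_2}\Gamma^{l_3}\in\cK(\delta^{l_1+l_2},1/\eta)$ for integers $l_i\ge0$.
\end{proposition}

\proof With $q=X(0)$, every solution satisfies
\begin{equation}\label{mod}
\partial_x|r|^2=2(1-|r|^2)\Re(\bar qr)-2|r|^2\bigl(\ch\,\Im k+\sh\,\Im\omega\,\Re r\bigr),
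\end{equation}
and the last bracket is at least $\sin\eta$ for $|r|\le1$. So the solution maps $\cM_{x,y}$, $y<x$, are M\"obius maps sending the closed disc into the open disc. Since
\begin{equation}\label{logG}
\partial_x\log\Gamma=-\Re X'-n,
\end{equation}
they contract the metric $\Gamma|\d r|$ by the factor $\e^{-(x-y)\sin\eta}$. The hyperbolic diameter of the range of $\cM_{y+1,y}$ is finite, with a law independent of $y$. Hence the nested ranges of $\cM_{x,y}$ shrink to a point $r(x)$ as $y\to-\infty$. This gives the first assertions; for $\eta=\pi/2$ the equation has real coefficients.

As $|r|\le1$, the process $r$ is slow of size $1$, with $\varpi=\Re k$. Write
\[
r(x)=\int_{-\infty}^x\e^{ik(x-y)}\bigl(q+ik(\ch-1)r+\tfrac12X''r^2\bigr)\d y,\qquad X''=-\tfrac b2u_t+i\omega\sh .
\]
Lemma \ref{parts}, applied on consecutive intervals of length $1/\eta$, gives $r=O(\delta)$. Since $b=\delta\sqrt\eta$, it follows that $r$ is slow of size $\delta$. A second application gives {\it ii)}.

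Next, (\ref{mod}) is a linear differential inequality for $1/\Gamma$. Integrate it over $[x-\ell,x]$ with $\ell\le1/\eta$ and use Jensen's inequality:
\[
\Gamma(x)\le\frac C{\eta\ell}\,\e^{S},\qquad S=\frac2\ell\int_{x-\ell}^x\d y\int_y^x\Re(\bar qr)=O(b\sqrt\ell).
\]
With $\ell=1/(\eta K)$ we find ${\mathbb P}(\Gamma>CK)\le{\mathbb P}(S>1)\le C_NK^{-N}$ for all $K\ge1$ and all $N$. Thus $\Gamma=O(1)$, and $\Gamma$ is slow by (\ref{logG}).

Finally, the hyperbolic distance from $r(x)$ to $\cM_{x,x-d}(0)$ is at most $\e^{-d\sin\eta}\,{\rm artanh}|r(x-d)|=O(\delta\e^{-d\sin\eta})$. On the geodesic joining them, $\Gamma\le4\Gamma(x)\Gamma(x-d)$. This proves {\it iii)}. \qed

In particular, (\ref{nj}) shows that
\begin{equation}\label{nK}
n\in\cK(g,1/\eta).
\end{equation}
Now apply (\ref{ibp}) to $m$, with $M=r\Gamma$. It writes $m\,\d x$ as a sum of three terms: a density in $\cK(g\eta,1/\eta)$, the differential of a process in $\cK(g\sqrt\eta,1/\eta)$, and an It\^o differential with integrand $O(g\sqrt\eta)$. Consequently:
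\begin{equation}\label{mK}
\begin{gathered}
\hbox{for weights with }|h'|\le\sqrt\eta\,\|h\|_\infty\hbox{ and }\|h'\|_2\le\sqrt\eta\,\|h\|_2,\\
\hbox{Lemma \ref{sum} applies to $m$ with }a\sqrt l=g\sqrt\eta,\ \ l=1/\eta .
\end{gathered}
\end{equation}

\subsection{Approximate conservation laws}

Let $r(t,x)$ be the Riccati variable of the Cauchy data at time $t$. Define
\[
Y=-i\partial_\theta X=\omega\ch r+\tfrac k2\sh(1+r^2),\qquad Z=-i\partial_\theta T=k\ch r+\tfrac\omega2\sh(1+r^2).
\]

\begin{proposition}\label{cons}
One has $r_t=T(r)+e$, where $e$ is slow of size $g^2\delta$. Along the solution,
\begin{align}
\partial_tX'-\partial_xT'&=X''e-\tfrac b2R(u)\,r,\label{c1}\\
\partial_tn-\partial_xj&=\cE:=2\Re(e\,\partial_rn),\label{c2}\\
\partial_tY-T'Y&=\partial_xZ-X'Z+e\,\partial_rY .\label{c3}
\end{align}
Furthermore $\cE\in\cK(g^3,\Lambda/\eta)$.
\end{proposition}

\proof For smooth data, (\ref{curv}) shows that $e=r_t-T$ solves
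\begin{equation}\label{eeq}
e_x=X'e+\tfrac b4R(u)(1-r^2).
\end{equation}
To pass to Gibbs data, start the $x$-equation at $x=y_0$ with the value $\tanh\bigl(\frac b4\int_0^tu_x(s,y_0)\d s\bigr)$. The initial value of $e$ then contains no derivative of $u$. In the variable $w=2\,{\rm artanh}\,r$ both equations have additive noise, namely $\frac b2u_t$ and $\frac b2u_x$. They are therefore stable under locally uniform approximation of $u(0,\cdot)$ and $W$ by smooth functions. By the contraction property and Proposition \ref{ric}, the influence of $y_0$ disappears as $y_0\to-\infty$. We obtain $r_t=T+e$ with
\begin{equation}\label{eform}
e(x)=\tfrac b4\int_{-\infty}^xR(u(y))\,(1-r(y)^2)\,\cM'_{x,y}(r(y))\,\d y .
\end{equation}

Mollifying $u$ and $w$ in $x$ justifies the chain rule, with Stratonovich integrals at each fixed time. Equations (\ref{c1}), (\ref{c2}) and (\ref{c3}) then follow from (\ref{curv}) by taking, respectively, the $r$-derivative, the hyperbolic divergence and the $\theta$-derivative. The right side of (\ref{curv}) is divergence free and does not depend on $\theta$.

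Let $\vartheta_x=\Im X'$ and $\Phi=\Gamma\e^{-i\vartheta}$. If $\vartheta$ is normalised at the left end of an interval, then $\Phi$ is slow of size $1$ on that interval. By (\ref{logG}),
\[
\cM'_{x,y}(r(y))=\Phi(y)\Phi(x)^{-1}\exp\Bigl(-\int_y^xn\Bigr),
\]
where $|\Phi(x)|\ge1$ and the exponential is monotone in $y$. On an interval of length $1/\eta$, Lemma \ref{parts} and Kolmogorov's chaining argument show that the supremum of the partial integrals of $R(u)(1-r^2)\Phi$ is $O(g^2\eta^{-1/2})$. Integration by parts in (\ref{eform}), followed by summation over the intervals, gives $e=O(g^2\delta)$. Then (\ref{eeq}) shows that $e$ is slow of this size.

As $\partial_rn=O(\eta\delta)$, we have $\cE=O(g^3)$. In (\ref{eform}), discard $y<x-d/2$ and replace $r(y)$ by $\cM_{y,x-d}(0)$. Holomorphic self-maps of the disc satisfy $|\cM'|\le\Gamma$ and $|\cM''|\le C\Gamma^2$, so this changes $e$ by $O(g^{-C}\e^{-\eta d/C})$. The last assertion follows from $\min(g^3,g^{-C}\e^{-\eta d/C})\le Cg^3\e^{-\eta d/C'\Lambda}$. \qed

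\section{Exponential damping}\label{s5}

Recall from Theorem \ref{classical} that $\cW_g$ is the high temperature limit of $\beta\cW_\beta$.

\begin{theorem}\label{main}
Let $\sigma>0$, and set
\[
t=\frac\sigma{g^2\log(1/g)},\qquad\gamma(p)=\frac1{32\pi(1+p^2)^{3/2}}\,.
\]
Then
\[
\lim_{g\to0}\int_\rr\Bigl|\widehat\cW_g(t,p)-\frac{\cos\bigl(t\sqrt{p^2+1+g/4}\bigr)}{1+p^2}\,\e^{-\sigma\gamma(p)}\Bigr|\,\d p=0 .
\]
\end{theorem}

\subsection{Proof of Thm.~\ref{main}}

Fix $p_0=\sinh\xi_0\neq0$. All estimates below are uniform for $p_0$ in compact subsets of $\rr\setminus\{0\}$, and constants may depend on $\sigma$. Put
\[
\nu_0=\cosh\xi_0,\qquad v=\tanh\xi_0,\qquad\kappa=g\Lambda^{1/4},\qquad\theta_*=\xi_0+i\kappa .
\]
The choice of $\kappa$ ensures that $g/\kappa\to0$ and $\kappa^2t\to0$. At $\theta=\theta_*$,
\begin{equation}\label{kin}
\omega-vk=\nu_0^{-1}\cos\kappa,\qquad k-v\omega=i\nu_0^{-1}\sin\kappa .
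\end{equation}
Let $f^\circ$ be a smooth probability density supported in $[0,1]$, and let $f_\tau(x)=\kappa f^\circ(\kappa(x+v\tau))$. The central object is
\[
F_\theta(\tau)=\int_0^\tau\d\tau'\int f_{\tau'}\,(T'-vX')(\tau',x)\,\d x,\qquad F_\theta=F_\theta(t).
\]
It is an $L^2$-valued holomorphic function of $\theta$, and it is real for $\eta=\pi/2$.

\paragraph{A wave packet only acquires a phase}
In this paragraph and the next, $\theta=\theta_*$. Define $\vartheta$ by $\vartheta_x=\Im X'$ and $\int f_\tau\vartheta\,\d x=\Im F_{\theta_*}(\tau)$. Then $\vartheta_t=\Im T'+\Delta$, where $\int f_\tau\Delta\,\d x=0$ and $\Delta_x$ is the imaginary part of the right side of (\ref{c1}). Lemma \ref{parts} gives $\Delta=O(g^2)$ on the support of $f_\tau$.

The function $\Phi=\Gamma\e^{-i\vartheta}$ therefore satisfies
\[
\Phi_x=-(X'+n)\Phi,\qquad\Phi_t=-(T'+j+O(g^2))\Phi .
\]
Let $A(\tau)=\int f_\tau Y\Phi\,\d x$. By (\ref{c3}) and $j=vn+m$,
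\[
\dot A=\int(f_\tau'-f_\tau n)(vY-Z)\Phi\,\d x-\int f_\tau mY\Phi\,\d x+O(g^2\delta).
\]
By (\ref{kin}), $vY-Z$ is the sum of $O(\kappa\delta)$ and a bounded multiple of $\sh(1+r^2)$. The first part contributes $O(\kappa^2\delta)$. In the remaining terms, those containing $\sh^2$ contribute $O(\kappa g)$. Up to a phase independent of $x$, all the others have the form $\kappa^2b\int h\phi(u)M\,\d x$ with $h,\phi,M$ as in Lemma \ref{parts}, $a=1$ and $\ell=1/\kappa$. Hence $\dot A=O(\kappa^2\delta)$, and $\|A(t)-A(0)\|_2=o(\delta)$.

On the support of $f_\tau$, Lemma \ref{parts} also gives
\[
\vartheta=\Im F_{\theta_*}(\tau)+(x+v\tau-\bar x)\Re k+O(\delta),\qquad\bar x=\textstyle\int xf_0\,\d x .
\]
Moreover $Y\Gamma=\nu_0r+o(\delta)$. Insert Proposition \ref{ric} {\it ii)} and define
\begin{gather*}
{\sf a}(\tau)=\int\zeta(y+v\tau)\,\e^{-i(y+v\tau)\Re k}\,(u_t+i\nu_0u)(\tau,y)\,\d y,\\
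\zeta(y)=\sqrt\kappa\int_y^\infty f_0(x)\,\e^{-(x-y)\Im k}\,\d x .
\end{gather*}
We find $A(\tau)=\frac14\nu_0\delta\,\e^{i\bar x\Re k}\e^{-i\Im F_{\theta_*}(\tau)}{\sf a}(\tau)+o(\delta)$. Therefore
\begin{equation}\label{phase}
\bigl\|{\sf a}(t)-\e^{i\Im F_{\theta_*}}\,{\sf a}(0)\bigr\|_2\to0 .
\end{equation}
We note that $\|\zeta\|_2\le C$, and that $|\hat\zeta(p)|^2\ge1/(C\kappa)$ for $|p|\le\kappa$.

\paragraph{The mean of the phase}
The drift of $r^l$ is $ilk\,r^l+\alpha_0$, with $\alpha_0=\frac{il\omega}2\sh\,(r^{l-1}+r^{l+1})+O(g)$. If $({\cal A}+ilk)\chi=\phi$, then It\^o's formula and stationarity give $\E[\phi(u)r^l]=-\E[\chi\alpha_0]$. For odd $\phi$ this implies
\[
|\E[\phi(u)r^l]|\le C_l\,b\,\|\phi(u)\|_2 .
\]
For even $\phi$ with $\phi(u),\phi'(u)=O(1)$, the solution $\chi$ is even and $O(1)$, because $p_0\ne0$. Applying the last bound to the odd function $\chi\sh$ gives $\E[\phi(u)r^2]=O(g)$.

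The drift of $ur$ has mean zero. With these two bounds and $\E u^2=\frac12+O(g)$, this yields
\[
(1-ik)\E[ur]=\tfrac18i\omega b+O(b^3).
\]
In addition,
\[
\E[u_xr]=\E[D(u)r]=-\E[ur]+O(b^3),\qquad\E[u_tr]=\tfrac b8\E[1-r^2]=\tfrac b8+O(b^3),
\]
while $\E[\sh r]=O(g)$ and $\E\ch=1+g/16+O(g^2)$. We insert these values into
\[
T'-vX'=i(\omega-vk)\ch-\tfrac b2(u_x-vu_t)r+i(k-v\omega)\sh r .
\]
Using (\ref{kin}) and $\omega^2=1+k^2$, we obtain
\begin{equation}\label{mean}
\E\,\Im F_{\theta_*}=t\,\frac{1+g/8}{\nu_0}+O(\kappa^2t)=t\Bigl(\sqrt{p_0^2+1+g/4}-vp_0\Bigr)+o(1).
\end{equation}

\paragraph{Transport of the real part}
Fix a small $\epsilon>0$. Let $|\xi-\xi_0|\le2$ and $\kappa/2\le\eta\le2$, and set $w=\tanh\xi$. By (\ref{logG}) and its analogue
\[
\partial_t\log\Gamma=-\Re T'-j+2\Gamma\Re(\bar re),
\]
we have $\Re F_\theta=-\int_0^t\!\int f_\tau(j-vn)\,\d x\,\d\tau+O(\delta^2)$.

We compare $f_\tau$ with a wider density, which moves with the velocity $-w$ of $n$:
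\[
f^\sharp_\tau(x)=\frac1{\epsilon\eta t}\,f^\circ\Bigl(\frac{x+vt-w(t-\tau)}{\epsilon\eta t}\Bigr),\qquad H_\tau(x)=\int_{-\infty}^x(f_\tau-f_\tau^\sharp).
\]
Differentiate $\int H_\tau n\,\d x$ with the help of (\ref{c2}) and $j=wn+m$. This gives
\begin{equation}\label{transport}
\Re\widetilde F_\theta=\int H_t\,\tilde n(t)-\int H_0\,\tilde n(0)-\int_0^t\!\d\tau\!\int\bigl(f_\tau^\sharp\,\tilde m+H_\tau\,\widetilde\cE\,\bigr)(\tau)+O(\delta^2).
\end{equation}
Each spatial integral involves a single time, so the estimates of Section \ref{s4} apply to it. We have $|H_\tau|\le1$, with support of length at most $C(\kappa^{-1}+\eta t+|\xi-\xi_0|t)$. For small $g$, the weight $f_\tau^\sharp$ satisfies the conditions in (\ref{mK}). Lemma \ref{sum}, (\ref{nK}), (\ref{mK}) and Proposition \ref{cons} give
\begin{equation}\label{apriori}
\|\Re\widetilde F_\theta\|_2\le C_\epsilon\Bigl(\frac g{\sqrt{\kappa\eta}}+g\sqrt t\,\Bigl(1+\frac{|\xi-\xi_0|}\eta\Bigr)^{1/2}\Bigr).
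\end{equation}
Here $g\sqrt t=\sqrt{\sigma/\Lambda}$. The term with $\cE$ is smaller than the bound for the terms with $n$ by the factor
\begin{equation}\label{gain}
g^2t\sqrt\Lambda=\sigma\Lambda^{-1/2}.
\end{equation}

\paragraph{From the real part to the imaginary part}
Let $\theta_\pm(\rho)=\theta_*+\rho(\pm\cos\epsilon+i\sin\epsilon)$. Apply Cauchy's theorem to $\widetilde F_\theta/(\theta-\theta_*)$ on the sector of radius one between these two rays, and take real parts:
\[
(\pi-2\epsilon)\,\Im\widetilde F_{\theta_*}=-\int_0^1\bigl(\Re\widetilde F_{\theta_+}-\Re\widetilde F_{\theta_-}\bigr)\frac{\d\rho}\rho+\int_\epsilon^{\pi-\epsilon}\Im\widetilde F_{\theta_*+\e^{i\alpha}}\,\d\alpha .
\]
Three parts of the right side tend to zero in $L^2$.
\begin{itemize}
\item[--] {\em The arc.} By (\ref{apriori}) and interior estimates for harmonic functions, $\partial_\theta\widetilde F_\theta\to0$ uniformly on the region between the arc and the line $\eta=\pi/2$. On that line $\Im\widetilde F_\theta=0$.
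\item[--] {\em The range $\rho\le\kappa/4$.} The interior estimate on the disc of radius $\kappa/2$ bounds the difference of the real parts by $C_\epsilon(\rho/\kappa)(g/\kappa+g\sqrt t)$.
\item[--] {\em The ranges $\kappa/4\le\rho\le g\Lambda^3$ and $\Lambda^{-3}\le\rho\le1$.} By (\ref{apriori}) they contribute at most $C_\epsilon(g/\kappa+g\sqrt t\,\log\Lambda)$.
\end{itemize}

There remains the range ${\cal R}=[g\Lambda^3,\Lambda^{-3}]$, of logarithmic length $\Lambda(1+o(1))$. On it,
\[
\eta=\rho\sin\epsilon\,(1+o(1)),\qquad w-v=\pm\rho\,\nu_0^{-2}\cos\epsilon\,(1+o(1)).
\]
Both $1/\kappa$ and $\Lambda^2/\eta$ are $o(\epsilon\eta t)$, and in fact $\Lambda/\eta\le C_\epsilon\Lambda^{-4}\eta t$. Up to errors smaller than any power of $g$, the exponential tails in Lemma \ref{sum} can thus be absorbed by enlarging the supports by $\epsilon\eta t$.

We need an elementary bound. For one of the two signs, let $J_\rho$ be an interval of length at most $\alpha\rho t$ containing $x_0+(w-v)y$, where $x_0$ and $y\in[0,t]$ are fixed. Then
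\begin{equation}\label{geom}
\Bigl\|\int_{\cal R}{\bf 1}_{J_\rho}\,\frac{\d\rho}{\rho^{3/2}}\Bigr\|^2_{L^2(\rr)}\le C\alpha t\Lambda\,\min(1,\alpha t/y).
\end{equation}
Indeed, $|J_\rho\cap J_{\rho'}|\le\alpha t\min(\rho,\rho')$, and the intersection is empty unless $|\rho-\rho'|y\le C\alpha t(\rho+\rho')$.

Let $I_\pm(\rho)$ be the interval between $0$ and $(w-v)t$. We integrate (\ref{transport}) against $\d\rho/\rho$ over ${\cal R}$, and estimate the terms by Lemma \ref{sum} and (\ref{geom}).
\begin{itemize}
\item[--] $H_t$ and $H_0\mp{\bf 1}_{I_\pm}$ are bounded, and are supported in at most two intervals with $\alpha=C\epsilon^2$. Their contribution is at most $Cg\epsilon^{-1/2}(\epsilon^2t\Lambda)^{1/2}\le C\sqrt\epsilon$.
\item[--] For the term with $m$, take $\alpha=C\epsilon^2$ and $y=t-\tau$. The amplitude $g\sqrt\eta\,\|f^\sharp_\tau\|_\infty$ is at most $Cg\epsilon^{-3/2}t^{-1}\rho^{-1/2}$. We obtain $Cg\sqrt{\epsilon\Lambda/(t-\tau)}$ at time $\tau$, and hence $C\sqrt\epsilon$ in total.
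\item[--] For the term with $\cE$, take $\alpha=C$ and $y=0$. By (\ref{gain}) it contributes at most $C_\epsilon\Lambda^{-1/2}$.
\item[--] The term $O(\delta^2)$ contributes at most $C_\epsilon\Lambda^{-3}$.
\end{itemize}
Only the integrals of $\tilde n(0)$ over $I_\pm(\rho)$ are left.

\paragraph{The law of the phase}
Let $\varsigma=i\nu_0/(1+ip_0)$, so that $|\varsigma|=1$, and define the Gaussian process
\[
r_1(x)=\tfrac b4\int_{-\infty}^x\e^{ik(x-y)}(\d W+\varsigma\,\d B).
\]
Proposition \ref{ric} {\it ii)} and $u=u_0+O(g)$ give $r=r_1+O(\delta^3+b+\rho\delta)$. For $\rho\in{\cal R}$, (\ref{nj}) then shows that
\[
n-\Im k-2\,\Im k\,|r_1|^2=O(C_\epsilon g\Lambda^{-3/2}).
\]
This difference also lies in $\cK(g,1/\eta)$. Taking the geometric mean of the two bounds, we see that it lies in $\cK(C_\epsilon g\Lambda^{-3/4},1/\eta)$. By Lemma \ref{sum} and (\ref{geom}) its contribution tends to zero. We have proved
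\begin{equation}\label{approx}
\limsup_{g\to0}\|\Im\widetilde F_{\theta_*}-Q\|_2\le C\sqrt\epsilon,
\end{equation}
where $C$ does not depend on $\epsilon$ and
\[
Q=\frac1{\pi-2\epsilon}\sum_\pm\int_{\cal R}\frac{\d\rho}\rho\;2\,\Im k\int_{I_\pm(\rho)}\bigl(|r_1|^2-\E|r_1|^2\bigr)\d x .
\]

For two spectral parameters and $x\ge x'$,
\[
\E\bigl[r_1(x)\overline{r_1'(x')}\bigr]=\frac{ig}8\,\frac{\e^{ik(x-x')}}{k-\bar k'} .
\]
The covariance without complex conjugation has denominator $k+k'$, which is close to $2p_0\ne0$. Its contribution to ${\rm Var}\,Q$ tends to zero. So do the effects of the end points of the intervals, since $\rho^2t\to\infty$ uniformly on ${\cal R}$. By Wick's theorem, the covariance of $2\Im k\,|r_1|^2$ and $2\Im k'\,|r_1'|^2$, integrated over $x-x'$, is to leading order
\[
\frac{g^2}{32}\,\frac{\Im k+\Im k'}{|k-\bar k'|^2}\,.
\]
Multiply by $|I_\pm(\rho)\cap I_\pm(\rho')|$, put $\rho'=y\rho$, and use $g^2t\Lambda=\sigma$. As $g\to0$, the variance of $Q$ converges to
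\[
V_\epsilon=\frac{\sigma\cos\epsilon}{16(\pi-2\epsilon)^2\nu_0^3}\int_0^\infty\frac{\min(1,y)\,(1+y)\sin\epsilon}{(1-y)^2\cos^2\epsilon+(1+y)^2\sin^2\epsilon}\,\frac{\d y}y\,.
\]
The integral tends to $\pi$ as $\epsilon\to0$. Hence
\begin{equation}\label{var}
\lim_{\epsilon\to0}V_\epsilon=\frac\sigma{16\pi\nu_0^3}=2\sigma\gamma(p_0).
\end{equation}

The variable $Q$ is a centred quadratic form in the white noise $(\d B,\d W)$. Its kernel $K$ satisfies $2\|K\|_{\rm HS}^2={\rm Var}\,Q$ and
\[
\|K\|\le C\int_{\cal R}\frac g\eta\,\frac{\d\rho}\rho\le C_\epsilon\Lambda^{-3}.
\]
Weighting the Gaussian measure by $\e^{iQ}$ replaces its covariance by $(1-2iK)^{-1}$ and its mass by $\det_2(1-2iK)^{-1/2}$. Therefore, for Wiener integrals $G_1,G_2$ and fixed $\epsilon$,
\begin{equation}\label{gauss}
\E[G_1G_2\,\e^{iQ}]=\e^{-V_\epsilon/2}\,\E[G_1G_2]+o(1)\,\|G_1\|_2\|G_2\|_2 .
\end{equation}

\paragraph{The two point function}
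Replacing $u$ by $u_0$ changes ${\sf a}(0)$ by $O(g\kappa^{-1/2})$. Since $u-u_0\in\cK(\sqrt g,1)$, it changes $u(0,h)=\int hu(0,x)\,\d x$ by at most $C\sqrt g\,\|h\|_2$ in $L^2$. So (\ref{gauss}) can be applied to these two variables. Combine it with (\ref{phase}), (\ref{approx}) and (\ref{var}), letting $g\to0$ and then $\epsilon\to0$. We obtain, uniformly for $\|h\|_2\le1$,
\[
\E[{\sf a}(t)\,u(0,h)]=\e^{i\Omega-\sigma\gamma(p_0)}\,\E[{\sf a}(0)\,u(0,h)]+o(1),\qquad\Omega:=\E\,\Im F_{\theta_*}.
\]
Take the supremum over $h$, and use Plancherel's theorem and the lower bound on $\hat\zeta$:
\[
\frac1\kappa\int_{|p-p_0|\le\kappa/2}\Bigl|(\partial_t+i\nu_0)\widehat\cW_g(t,p)-i\nu_0\,\e^{i(\Omega+vpt)-\sigma\gamma(p_0)}\,\widehat\cW_g(0,p)\Bigr|^2\d p\to0 .
\]
By (\ref{mean}), on this window $\Omega+vpt=t\sqrt{p^2+1+g/4}+o(1)$. Also $\widehat\cW_g(0,p)\to(1+p^2)^{-1}$ uniformly. As $\widehat\cW_g$ is real, taking imaginary parts shows that the integrand in Theorem \ref{main} tends to zero on average over the window. A compact subset of $\rr\setminus\{0\}$ is covered by $O(1/\kappa)$ windows, and the remaining momenta are controlled by (\ref{bl}). \qed

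\section{Outlook}\label{s6}

By (\ref{bl}), Theorem \ref{main} also holds in $L^2(\d p)$. A free wave of momentum $p$ is concentrated at $|x|/t=|p|/\nu(p)$ for large $t$. Let $\cW^{(0)}$ be the free classical two point function with squared mass $1+g/4$. The theorem then reads
\[
\cW_g(t,x)=\exp\Bigl(-\frac{g^2\log(1/g)}{32\pi}\,t\,\Bigl(1-\frac{x^2}{t^2}\Bigr)_+^{3/2}\Bigr)\,\cW^{(0)}(t,x)+o(1)
\]
in $L^2(\d x)$, at the times considered.

Bros and Buchholz \cite{BB1,BB3} proposed to describe a particle in a heat bath by a discrete term in their representation. Such a term is a free two point function multiplied by a function of $x$ alone. The factor found here depends on $t$ at fixed $x$, and the damping is strongest for a particle at rest. Our result does not exclude a discrete term whose weight vanishes as $g\to0$.

The main question left open is the limit $\lambda\to0$ at fixed $\beta$. The golden rule integral has the same logarithmic divergence there, so one expects a rate proportional to $\lambda^2\log(1/\lambda)$. A proof along the present lines would require a quantum substitute for the Riccati variable.

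\begin{thebibliography}{99}
\bibitem{AS} G. Aarts and J. Smit, Classical approximation for time-dependent quantum field theory: diagrammatic analysis for hot scalar fields, Nucl. Phys. B 511 (1998) 451--478.
\bibitem{AKNS} M. J. Ablowitz, D. J. Kaup, A. C. Newell and H. Segur, Method for solving the sine-Gordon equation, Phys. Rev. Lett. 30 (1973) 1262--1264.
\bibitem{BL} H. J. Brascamp and E. H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, J. Funct. Anal. 22 (1976) 366--389.
\bibitem{BB1} J. Bros and D. Buchholz, Particles and propagators in relativistic thermo field theory, Z. Phys. C 55 (1992) 509--513.
\bibitem{BB2} J. Bros and D. Buchholz, Towards a relativistic KMS-condition, Nucl. Phys. B 429 (1994) 291--318.
\bibitem{BB3} J. Bros and D. Buchholz, Asymptotic dynamics of thermal quantum fields, Nucl. Phys. B 627 (2002) 289--310.
\bibitem{Co} A. Connes, Classification of injective factors, Ann. of Math. 104 (1976) 73--115.
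\bibitem{DH} Y. Deng and Z. Hani, Full derivation of the wave kinetic equation, Invent. Math. 233 (2023) 543--724.
\bibitem{FKSS} J. Fr\"ohlich, A. Knowles, B. Schlein and V. Sohinger, A microscopic derivation of time-dependent correlation functions of the 1D cubic nonlinear Schr\"odinger equation, Adv. Math. 353 (2019) 67--115.
\bibitem{GeJ1} C. G\'erard and C. D. J\"akel, Thermal quantum fields without cut-offs in 1+1 space-time dimensions, J. Funct. Anal. 220 (2005) 157--213.
\bibitem{GeJ2} C. G\'erard and C. D. J\"akel, On the relativistic KMS condition for the $P(\phi)_2$ model, arXiv:math-ph/0609088.
\bibitem{GR} D. Yu. Grigoriev and V. A. Rubakov, Soliton pair creation at finite temperatures, Nucl. Phys. B 299 (1988) 67--78.
\bibitem{HK} R. H\o egh-Krohn, Relativistic quantum statistical mechanics in two-dimensional space-time, Commun. Math. Phys. 38 (1974) 195--224.
\bibitem{JR} C. D. J\"akel and F. Robl, The relativistic KMS condition for the thermal $n$-point functions of the $P(\phi)_2$ model, arXiv:1103.3609.
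\bibitem{KMV} R. Killip, J. Murphy and M. Visan, Invariance of white noise for KdV on the line, Invent. Math. 222 (2020) 203--282.
\bibitem{LS} J. Lukkarinen and H. Spohn, Weakly nonlinear Schr\"odinger equation with random initial data, Invent. Math. 183 (2011) 79--188.
\bibitem{MV} H. P. McKean and K. L. Vaninsky, Statistical mechanics of nonlinear wave equations, in: Trends and Perspectives in Applied Mathematics, Springer (1994) 239--264.
\bibitem{NRT} H. Narnhofer, M. Requardt and W. Thirring, Quasiparticles at finite temperatures, Commun. Math. Phys. 92 (1983) 247--268.
\bibitem{Si} B. Simon, The $P(\phi)_2$ Euclidean (Quantum) Field Theory, Princeton University Press (1974).
\bibitem{YLK} T. Young, J. Lloyd and C. von Keyserlingk, Breakdown of Fermi's golden rule in 1d systems at non-zero temperature, preprint (2025).
\end{thebibliography}
\end{document}
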